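\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\dv}{div}
\newcommand{\op}{^{\rm op}}
\newcommand{\ot}{\otimes}
\newcommand{\kb}{\overline{k}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}

\begin{document}

\title{A counterexample to Cohn's conjecture on equations over skew fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $k$ be an algebraically closed field of any characteristic. We construct a
division algebra $K$ with center $k$ and a nontrivial equation
$a_1xb_1+\cdots+a_8xb_8=1$ over $K$ which has no solution in any $k$-algebra
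containing $K$. It follows that $K$ has no algebraically closed extension, that
no existentially closed division $k$-algebra is algebraically closed, and that
Cohn's conjecture on nonzero singular eigenvalues is false. The construction
works over every perfect field with more than two elements, with
$K\ot_k\kb$ a division ring.
\end{abstract}
\maketitle

\section{Introduction}

A polynomial over a division algebra $K$ with center $k$ is a sum of words
$a_0xa_1\cdots xa_d$, in which the unknown commutes with $k$ but with no other
coefficient. The basic existence problem for such polynomials, due to Cohn, asks
for an analogue of Kronecker's theorem: if $k$ is algebraically closed in $K$,
does every nonconstant polynomial have a zero in some division $k$-algebra
containing $K$? (See \cite[Ch.~8]{C77} and \cite[Ch.~8]{C95}.) The main theorem,
in section~4, answers this in the negative. The polynomial has degree one, and
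$k$ may be any algebraically closed field.

Some hypothesis on $k$ has always been necessary, since $ix-xi=1$ has no solution
when $i^2=-1$ and $2\neq0$. Cohn \cite{C73} analyzed the equation $ax-xb=c$ and
showed that it is solvable in an extension whenever $a$ or $b$ is transcendental
over $k$. Thus for two terms only algebraic elements stand in the way.
Makar-Limanov \cite{ML} constructed in characteristic zero a noncommutative
division algebra in which every nonconstant polynomial has a zero, which solves
the problem for its division subalgebras. Kolesnikov \cite{K1,K2} reworked this
construction and compared several notions of algebraic closure. Cohn also stated
the problem as a conjecture on matrices: if $k$ is algebraically closed in $K$,
a square matrix $T$ over $K$ which is not triangularizable over $k$ should make
$T-\lambda I$ singular for some $\lambda\neq0$ in an extension of $K$.

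A polynomial of degree one is governed by an element of $K\ot_kK\op$, and the
obstruction we use is a zero divisor in this ring. The closest earlier work is
therefore that of Rowen and Saltman \cite{RS}, who showed that a tensor product of
two division algebras over an algebraically closed field need not be a domain.
That phenomenon, and the idea of looking for it over products of elliptic curves,
are theirs. Over a field to which their example applies, it can replace
Proposition~\ref{prop-zero} below and gives an unsolvable equation, though not the
bound on the number of terms. We know of no place where this consequence has been
drawn. Our zero divisors come from a single identity between elliptic functions,
eq.~(\ref{eq: identity}). They are explicit, have eight terms, and require no
roots of unity and no restriction on the characteristic. In particular they are
defined over $\Q$ and over $\F_p$ for odd $p$, where the ground field is central
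in every extension ring.

In section~5 we deduce the statements on algebraically closed and existentially
closed division algebras (Corollaries~\ref{cor-ac} and~\ref{cor-ec}) and disprove
the matrix conjecture (Corollary~\ref{cor-matrix}). We also show that the
coefficients may be placed in one quaternion algebra. A converse,
Proposition~\ref{prop-converse}, records that zero divisors are the only
obstruction in degree one.

\section{Preliminaries on division algebras}

Algebras are associative and unital over a field $k$ with algebraic closure
$\kb$. An extension is an inclusion of $k$-algebras with the same unit. Unadorned
tensor products $\ot$ and free products $*$ are over $k$. The polynomials over a
division algebra $K$ are the elements of $K*k[x]$, and those in $K$ are called
constant. We call $K$ \textit{algebraically closed} if every nonconstant
polynomial over $K$ has a zero in $K$.

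For $r=\sum_ia_i\ot b_i$ in $K^e:=K\ot K\op$ and $y$ in an extension of $K$, we
write $r(y):=\sum_ia_iyb_i$. Then
\begin{equation}
\label{eq: action}
(sr)(y)=s(r(y))\qquad(r,s\in K^e).
\end{equation}

\begin{lemma}
\label{lemma-faithful}
If $K$ has center $k$ and $0\neq s\in K^e$, then $s(c)\neq0$ for some $c\in K$.
\end{lemma}
\begin{proof}
The tensor product of a simple algebra with center $k$ and a simple algebra is
simple, whatever their dimensions. Hence the homomorphism $K^e\to\End_kK$ is
injective.
\end{proof}

\begin{definition}
A division algebra $K$ is \textit{regular} if $K\ot\kb$ is a division ring.
\end{definition}

Over an algebraically closed field every division algebra is regular. In general,
regularity implies that $k$ is algebraically closed in $K$: if $a\in K$ is
algebraic, then $k(a)\ot\kb$ is a finite-dimensional domain over $\kb$, whence
$a\in k$.

We use three theorems of Cohn, for which see \cite[Chs.~4, 5]{C95} and
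\cite[Chs.~2, 7]{C06}.
\begin{enumerate}
\item The free product of two division algebras over a field is a fir (free ideal
ring).
\item The tensor ring of a bimodule over a division ring is a fir.
\item A fir $R$ embeds in its universal field of fractions. This is a division
ring generated by $R$, to which each automorphism of $R$ extends uniquely.
\end{enumerate}

\begin{lemma}
\label{lemma-joint}
If $k$ is perfect, any two regular division algebras $K_1$, $K_2$ are contained
in a regular division algebra with center $k$.
\end{lemma}
\begin{proof}
We first embed $K_1*K_2$ in a regular division algebra. The ring
$(K_1*K_2)\ot\kb$ is the free product over $\kb$ of the division rings
$K_i\ot\kb$, so it has a universal field of fractions $W$, in which $\kb$ is
central. The group $G=\mathrm{Gal}(\kb/k)$ acts on $W$, and $K_3:=W^G$ is a
division algebra containing $K_1*K_2$.

The multiplication map $K_3\ot\kb\to W$ is injective. Otherwise take a shortest
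nontrivial relation $\sum_iy_i\lambda_i=0$ with the $y_i\in K_3$ linearly
independent over $k$, $\lambda_i\in\kb$ and $\lambda_1=1$. Applying
$\gamma\in G$ and subtracting gives a shorter relation, so that every $\lambda_i$
lies in $\kb^G=k$, a contradiction. Thus $K_3\ot\kb$ is a domain. It is the union
of the subrings $K_3\ot k'$ with $k'/k$ finite, which are finite-dimensional over
$K_3$ and so are division rings. Hence $K_3$ is regular.

Since $k(t)$ is regular, we may continue and embed $K_n*k(t)$ in a regular
division algebra $K_{n+1}$ for each $n\geq3$. The union of the $K_n$, $n\geq3$, is
regular. Its center is $k$, because no element of $K_n\setminus k$ commutes with
$t$ in $K_n*k(t)$.
\end{proof}

\section{Preliminaries on elliptic curves and quaternion algebras}

In this section we attach two quaternion algebras to a pair of elliptic curves.
The standard facts on elliptic curves that we need are in \cite{Si}.

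\begin{lemma}
\label{lemma-curves}
If $k\neq\F_2$, there are elliptic curves $E$, $E'$ over $k$, not isogenous over
$\kb$, each with a $k$-rational point of order two.
\end{lemma}
\begin{proof}
The field $k$ contains one of $\Q$, $\F_p$ with $p$ odd, $\F_q$ with
$q=2^m\geq4$, or $\F_2(t)$. In each case we give two curves whose endomorphism
algebras over $\kb$ are not isomorphic.

Over $\Q$ take $y^2=x^3+x$ and $y^2=x^3+1$, with the points $(0,0)$ and $(-1,0)$.
The endomorphism algebras are $\Q(\sqrt{-1})$ and $\Q(\sqrt{-3})$.

By \cite[Theorem~4.1]{W} there is an elliptic curve over $\F_q$ with $q+1-a$
points whenever $a$ is prime to $q$ and $a^2\leq4q$, and also when $q$ is prime
and $a=0$. Over $\F_p$ with $p$ odd take $a=0$ and $a=2$. Both groups of points
have even order, and the first curve is supersingular while the second is
ordinary. Over $\F_q$ with $q=2^m\geq4$ take $a=1$ and $a=3$. Again the orders are
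even. These curves are ordinary, with endomorphism algebras $\Q(\sqrt{1-4q})$ and
$\Q(\sqrt{9-4q})$. The two fields differ, since
$(4q-1)(4q-9)=(4q-5)^2-16$ is not a square when $4q-5\geq11$.

Over $\F_2(t)$ take $y^2+xy=x^3+1$ and $y^2+xy=x^3+t^2$, with the points $(0,1)$
and $(0,t)$. The first curve is defined over a finite field, so its endomorphism
algebra is larger than $\Q$. The second has transcendental $j$-invariant $t^{-2}$,
so its endomorphism algebra is $\Q$.
\end{proof}

Fix such curves, with origins $O,O'$ and rational points $P,P'$ of order two. Let
$\sigma$ be the involution of $F:=k(E)$ induced by translation by $P$. By the
Riemann--Roch theorem there is $g\in F$ with polar divisor $(O)+(P)$. Since
$2P=O$, there is $f\in F$ with
\begin{equation}
\label{eq: div f}
\dv f=2(P)-2(O).
\end{equation}
We scale $f$ so that $f/g^2$ has the value $1$ at $O$. Define $F'$, $\sigma'$,
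$g'$, $f'$ from $E'$ in the same way.

\begin{lemma}
\label{lemma-identity}
In $F\ot F$ we have
\begin{equation}
\label{eq: identity}
(1\ot f-f\ot1)(1\ot f-\sigma f\ot1)
=(1\ot f)(1\ot g-g\ot1)(1\ot g-\sigma g\ot1).
\end{equation}
\end{lemma}
\begin{proof}
Regard $F\ot F$ as a ring of rational functions on the curve $E_F$, with $F\ot1$
as the field of constants. Let $z\in E(F)$ be the generic point of $E$. For
$\phi\in F$, the constants $\phi\ot1$ and $\sigma\phi\ot1$ are the values
$\phi(z)$ and $\phi(z+P)$. The points of a principal divisor add up to $O$, so
\begin{align*}
\dv(f-f(z))&=(z)+(-z)-2(O),\\
\dv(f-f(z+P))&=(z+P)+(P-z)-2(O),\\
\dv(g-g(z))&=(z)+(P-z)-(O)-(P),\\
\dv(g-g(z+P))&=(z+P)+(-z)-(O)-(P).
\end{align*}
Together with eq.~(\ref{eq: div f}), this shows that both sides of
eq.~(\ref{eq: identity}) have the divisor $(z)+(-z)+(z+P)+(P-z)-4(O)$. Their ratio
is therefore constant. Its value at $O$ is that of $f^2/(fg^2)$, which is $1$.
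\end{proof}

Let $M:=k(E\times E')$, the field of fractions of $F\ot F'$. We extend $\sigma$
and $\sigma'$ to $M$ by letting $\sigma$ fix $F'$ and $\sigma'$ fix $F$. Form the
crossed products
\begin{align}
A&:=M\oplus Mj, & jm&=\sigma(m)j, & j^2&=f',\label{eq: A}\\
B&:=M\oplus Mj', & j'm&=\sigma'(m)j', & j'^2&=f,\label{eq: B}
\end{align}
where $m\in M$. These are quaternion algebras over the fixed fields $M^\sigma$ and
$M^{\sigma'}$, in characteristic two as well.

\begin{prop}
\label{prop-division}
$A$ and $B$ are regular division algebras.
\end{prop}
\begin{proof}
By symmetry it suffices to treat $A$. The algebra $A\ot\kb$ is given by
eq.~(\ref{eq: A}) for the same curves over $\kb$. So we may assume $k=\kb$ and
show that $A$ is a division ring. By the splitting criterion for cyclic algebras
\cite[\S4.7]{GS}, we must show that $f'$ is not of the form $h\,\sigma(h)$ with
$h\in M$.

View $M$ as the function field of the curve $E'_F$. The involution $\sigma$ acts
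on this curve through its field of constants $F$, and fixes $O'$ and $P'$. If
$f'=h\,\sigma(h)$, then by eq.~(\ref{eq: div f}) the divisor
$$\Delta:=\dv h-(P')+(O')$$
satisfies $\Delta+\sigma\Delta=0$. Hence $\Delta$ has coefficient zero at each
closed point fixed by $\sigma$, and opposite coefficients at two points exchanged
by $\sigma$. It follows that $\Delta=\sigma\Gamma-\Gamma$ for some divisor
$\Gamma$.

Now $\Pic E'_F=\mathbb{Z}\,(O')\oplus E'(F)$. A point of $E'(F)$ is a morphism
$E\to E'$, which is constant because the curves are not isogenous. Thus
$E'(F)=E'(k)$, and $\sigma$ acts trivially on $\Pic E'_F$. Then $\Delta$ is
principal, and so is $(P')-(O')$. This is impossible, since $P'\neq O'$.
\end{proof}

\section{Main Theorem: an equation with no solution in any extension}

We first write down two zero divisors in $A\ot B$. This ring is a free left module
over its commutative subring $M\ot M$, with basis $1\ot1$, $j\ot1$, $1\ot j'$ and
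$J:=j\ot j'$. The subring $M\ot M$ is a domain, because $E\times E'$ is
geometrically integral. Writing $\tau:=\sigma\ot\sigma'$, we have
\begin{equation}
\label{eq: J}
Jw=\tau(w)J\quad(w\in M\ot M),\qquad J^2=f'\ot f.
\end{equation}
Consider the following elements of $M\ot M$:
\begin{align*}
u&:=1\ot f-\sigma f\ot1, & v&:=1\ot g-g\ot1,\\
u'&:=f'\ot1-1\ot\sigma'f', & v'&:=g'\ot1-1\ot g'.
\end{align*}

\begin{prop}
\label{prop-zero}
The elements
$$r:=uu'-vv'J,\qquad s:=\tau(uu')+vv'J$$
of $A\ot B$ are nonzero and satisfy $sr=0$. Each is a sum of eight simple tensors.
\end{prop}
\begin{proof}
Put $U=uu'$ and $V=vv'$. Each of $U$, $\tau(U)$ and $VJ$ is a sum of four simple
tensors. Since $g$ and $g'$ are not constant, $v$ and $v'$ are nonzero. Hence
$V\neq0$, and so $r\neq0$ and $s\neq0$.

On $F\ot F$ the involution $\tau$ acts as $\sigma\ot\mathrm{id}$, so
Lemma~\ref{lemma-identity} says that
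$$u\,\tau(u)=(1\ot f)\,v\,\tau(v).$$
On $F'\ot F'$ it acts as $\mathrm{id}\ot\sigma'$. The same lemma for $E'$, with
the tensor factors exchanged, says that
$$u'\,\tau(u')=(f'\ot1)\,v'\,\tau(v').$$
The product of these two equations is $U\tau(U)=V\tau(V)J^2$. By
eq.~(\ref{eq: J}),
$$sr=\tau(U)U-\tau(U)VJ+V\tau(U)J-V\tau(V)J^2=0.\qedhere$$
\end{proof}

\begin{theorem}
\label{th-main}
Let $k$ be a perfect field with more than two elements, for instance any
algebraically closed field. There are a regular division algebra $K$ with center
$k$ and a polynomial
\begin{equation}
\label{eq: p}
p(x)=a_1xb_1+\cdots+a_8xb_8-1\qquad(a_i,b_i\in K),
\end{equation}
nonconstant even as a function on $K$, which has no zero in any $k$-algebra
containing $K$. Equivalently, $p$ generates the unit ideal of $K*k[x]$.
\end{theorem}
\begin{proof}
By Proposition~\ref{prop-division} and Lemma~\ref{lemma-joint} there is a regular
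division algebra $K$ with center $k$ which contains $A$ and $B\op$. Then $A\ot B$
is a subalgebra of $K^e$, and we regard the elements $r$, $s$ of
Proposition~\ref{prop-zero} as elements of $K^e$. By Lemma~\ref{lemma-faithful}
there are $c,d\in K$ with $s(c)\neq0$ and $r(d)\neq0$. Put
$$p(x):=c^{-1}r(x)-1.$$
This has the form~(\ref{eq: p}), and $p(d)\neq p(0)$.

Suppose that $p(y)=0$ in some $k$-algebra containing $K$. Then $r(y)=c$, and
eq.~(\ref{eq: action}) gives
$$s(c)=s(r(y))=(sr)(y)=0,$$
a contradiction. The last assertion follows because a nonzero quotient of
$K*k[x]$ contains $K$.
\end{proof}

Substituting $x^n$ for $x$ gives a polynomial of any degree $n\geq1$ with no zero
in any extension.

\begin{example}
In characteristic zero the equation can be written down without geometry. Let
$F=k(f,g)$ and $F'=k(f',g')$ be the function fields defined by
$$g^2=f+f^{-1},\qquad g'^2=f'-3+3f'^{-1}.$$
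These belong to the two curves over $\Q$ in Lemma~\ref{lemma-curves}, and
$$\sigma(f,g)=(f^{-1},-g),\qquad\sigma'(f',g')=(3f'^{-1},-g').$$
Eq.~(\ref{eq: identity}) reduces to
$$(X-Y)(X-\beta Y^{-1})=X(X+\beta X^{-1}-Y-\beta Y^{-1})$$
with $\beta=1$ or $3$. Let $b\mapsto\overline{b}$ denote the anti-isomorphism
$B\to B\op\subseteq K$. The four tensors act by
\begin{align*}
u(y)&=y\overline{f}-f^{-1}y, & v(y)&=y\overline{g}-gy,\\
u'(y)&=f'y-3y\overline{f'}^{\,-1}, & v'(y)&=g'y-y\overline{g'},
\end{align*}
and the unsolvable equation is
$$u(u'(x))-v\bigl(v'(j\,x\,\overline{j'})\bigr)=c,$$
for any $c$ with $s(c)\neq0$. When $k=\Q$, it has no solution in any ring
containing $K$ as a unital subring, although every element of $K\setminus\Q$ is
transcendental.
\end{example}

\section{Corollaries and a converse in degree one}

We keep the hypotheses and notation of Theorem~\ref{th-main} and its proof.

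\begin{cor}
\label{cor-ac}
$K$ is not contained in any algebraically closed division $k$-algebra.
\end{cor}
\begin{proof}
The polynomial $p$ would have a zero there.
\end{proof}

The conclusion is the same if algebraic closure is defined by polynomials whose
unknown commutes with the whole center of the extension. Indeed $p$ remains
nonconstant in that sense, since $p(d)\neq p(0)$.

A division $k$-algebra $\Omega$ is \textit{existentially closed} if each finite
system of polynomial equations and inequations over $\Omega$ that has a solution
in some division $k$-algebra containing $\Omega$ has one in $\Omega$. A positive
answer to Cohn's problem would have made all such algebras algebraically closed
when $k=\kb$.

\begin{cor}
\label{cor-ec}
No existentially closed division $k$-algebra is algebraically closed.
\end{cor}
\begin{proof}
Write $r=\sum_{i=1}^8\alpha_i\ot\beta_i$ and $s=\sum_{l=1}^8\gamma_l\ot\delta_l$
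with all entries in $K$. The equation $sr=0$ reads
\begin{equation}
\label{eq: tensor}
\sum_{i,l}\gamma_l\alpha_i\ot\beta_i\delta_l=0\quad\text{in }K\ot K.
\end{equation}
Now treat $\alpha_i,\beta_i,\gamma_l,\delta_l,c,d$ as unknowns. Impose a basis of
the $k$-linear relations that hold in $K$ among the products $\gamma_l\alpha_i$,
a basis of those among the products $\beta_i\delta_l$, and the inequations
$s(c)\neq0$ and $r(d)\neq0$. This is a finite system over $k$.

Let $\Omega$ be existentially closed. The system has a solution in the universal
field of fractions of $\Omega*K$, hence one in $\Omega$. By the imposed relations,
there are $k$-linear maps from the spans of the two families of products into
$\Omega$ which take each product to the corresponding product for the new
solution. Applying their tensor product to eq.~(\ref{eq: tensor}) shows that the
new solution satisfies $sr=0$ in $\Omega^e$. As in the proof of the theorem,
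$r(x)-c$ is then a nonconstant polynomial over $\Omega$ with no zero.
\end{proof}

A \textit{singular eigenvalue} of a square matrix $T$ over a division ring is an
element $\lambda$ for which $T-\lambda I$ is not invertible.

\begin{cor}
\label{cor-matrix}
There is a square matrix over $K$, of size at most $8$, which is not
triangularizable over $k$ and has no nonzero singular eigenvalue in any division
$k$-algebra containing $K$.
\end{cor}
\begin{proof}
Rewrite $p(x)=\sum_{i=1}^na_ixb_i-1$ with $n\leq8$ minimal. Then the $a_i$ are
linearly independent over $k$, and so are the $b_i$. We have $n\geq2$, since
$a_1xb_1=1$ is solvable in $K$. Let $T=(b_ia_l)_{i,l}$, the product of the column
$(b_i)$ and the row $(a_l)$. For $Q\in GL_n(k)$, each entry of $QTQ^{-1}$ is the
product of a nontrivial $k$-linear combination of the $b_i$ and one of the $a_l$.
All these entries are nonzero, so $QTQ^{-1}$ is not triangular.

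Suppose that $\lambda\neq0$ is a singular eigenvalue in some extension. Then
$(T-\lambda I)y=0$ for a nonzero column $y=(y_i)$. Put $w=\sum_la_ly_l$. Then
$y_i=\lambda^{-1}b_iw$, so $w\neq0$ and $w=\sum_ia_i\lambda^{-1}b_iw$. Cancelling
$w$ gives $p(\lambda^{-1})=0$, contrary to the theorem.
\end{proof}

The matrix $T$ has rank one, so $0$ is a singular eigenvalue. Thus the corollary
does not bear on the weaker question of whether some singular eigenvalue, possibly
zero, always exists.

Free products were used to make $k$ the exact center. If a larger center is
allowed, with the unknown still required to commute only with $k$, they can be
avoided.

\begin{cor}
\label{cor-quaternion}
Let $k$ be algebraically closed. There is a quaternion division algebra $H$ over
a finitely generated extension field of $k$, and a nonconstant polynomial of the
form~(\ref{eq: p}) over $H$ with no zero in any $k$-algebra containing $H$.
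\end{cor}
\begin{proof}
Let $Z$ be the field of fractions of $M^\sigma\ot M^{\sigma'}$, and let $A_Z$,
$B_Z$ be the scalar extensions of $A$, $B$ from their centers to $Z$. Over an
algebraically closed field, the tensor product of a domain and a commutative
domain is a domain. (Reduce to a finitely generated commutative factor and
specialize by the Nullstellensatz.) Since $A_Z$ and $B_Z$ are central
localizations of $A\ot M^{\sigma'}$ and $M^\sigma\ot B$, they are division
algebras.

Let $Z_1$ be the function field of the Severi--Brauer variety of $A_Z\ot_ZB_Z$.
By Amitsur's theorem \cite[\S5.4]{GS}, the kernel of
$\mathrm{Br}\,Z\to\mathrm{Br}\,Z_1$ is $\{0,[A_Z]+[B_Z]\}$, which does not contain
$[A_Z]$. Hence $H:=A_Z\ot_ZZ_1$ is a division algebra, and
$H\op\cong B_Z\ot_ZZ_1$. The resulting map
$$A\ot B\longrightarrow H\ot_{Z_1}H\op\cong\End_{Z_1}H$$
is injective, because $A\ot B$ is free over $M^\sigma\ot M^{\sigma'}\subseteq Z_1$.
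So there are $c,d\in H$ with $s(c)\neq0$ and $r(d)\neq0$, and the proof of the
theorem applies.
\end{proof}

Next we note that in degree one there is no obstruction besides the one we have
used. The argument is an application of Cohn's method of embedding bimodules in
division rings, and we do not claim it as new.

\begin{prop}
\label{prop-converse}
Let $D$ be a division $k$-algebra, $r\in D^e$ and $c\in D$. The equation $r(x)=c$
has a solution in a division $k$-algebra containing $D$ if and only if $s(c)=0$
for all $s\in D^e$ with $sr=0$. If $D$ has center $k$, then all polynomials of
degree one over $D$ have zeros in such extensions if and only if $D^e$ is a
domain.
\end{prop}
\begin{proof}
Necessity follows from eq.~(\ref{eq: action}). For sufficiency form the
$D$-bimodule
$$N:=(D\oplus D^e)/D^e\cdot(-c,r),$$
and let $e$ and $y$ be the classes of $(1,0)$ and $(0,1\ot1)$. Then $e$ commutes
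with $D$, and $r(y)=ce$. If $e=0$, there is $s$ with $sr=0$ and $s(c)=-1$, which
the hypothesis excludes. The tensor ring of $N$ over $D$ is a fir. In its
universal field of fractions $k$ is central, $e$ is invertible and
$r(ye^{-1})=c$. The last assertion follows from the first and
Lemma~\ref{lemma-faithful}.
\end{proof}

This leaves a repaired form of Cohn's problem, which our examples do not decide.
If $D$ has center $k$ and $D\ot D\op$ is a domain, does every nonconstant
polynomial over $D$ have a zero in a division $k$-algebra containing $D$?

\end{document}
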